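\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ve}{\varepsilon}
\renewcommand{\S}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\allowdisplaybreaks

\title[A sharp Liouville type result on the three-sphere]{A sharp Liouville type result beyond the conformal threshold on the three-dimensional sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mathbf P_3^2=-\Delta+3/4$ be the conformal Laplacian of $\S^3$ and let $Q_3^2=3/4$. We prove that the perturbed critical equation
\[
\mathbf P_3^2(v)=Q_3^2(\ve v+v^5)\quad\text{on }\S^3
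\]
has a non-constant positive solution if and only if $\ve=0$ or $\ve<-1/3$. Equivalently, $-\Delta u+\lambda u=u^5$ has one if and only if $\lambda=3/4$ or $\lambda>1$. The main point is the Liouville type result for $3/4<\lambda\le1$, where both the method of moving spheres and Obata's identity have the wrong sign. No symmetry, stability or energy bound is assumed. The proof rests on a new pointwise estimate for the Hessian of $u^{-2}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbf P_n^{2s}$ be the GJMS operator of order $2s<n$ on $\S^n$ and let $Q_n^{2s}=\mathbf P_n^{2s}(1)$. The equation
\begin{equation}\label{eq-GJMS}
\mathbf P_n^{2s}(v)=Q_n^{2s}\big(\ve v+v^{\frac{n+2s}{n-2s}}\big)\quad\text{on }\S^n
\end{equation}
has no positive solution if $\ve\ge1$, and exactly one positive constant solution if $\ve<1$. We ask for which $\ve$ there are other positive solutions. All solutions in this paper are smooth.

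For $\ve=0$, conformal invariance provides a non-compact family of solutions. For $0<\ve<1$ and $s\ge1$, L\^e, Ng\^o and Nguyen \cite{LNN} proved that every positive solution is constant. Their work was motivated by the perturbation approach of Hang and Yang \cite{HY}. For $s=1$ the result goes back to Gidas and Spruck \cite{GS} and to Bidaut-V\'eron and V\'eron \cite{BVV}. These proofs use moving spheres or the identity of Obata \cite{Obata}, and the sign of $\ve$ is essential in both methods.

For $\ve<0$ the conclusion can fail at once. If $s=1$ and $n\ge4$, there are infinitely many positive solutions for every $\ve<0$; see Chen, Wei and Yan \cite{CWY} for $n\ge5$ and V\'etois and Wang \cite{VW} for $n=4$. Among second order equations this leaves $n=3$, which we settle here. With
\[
u=(3/4)^{1/4}v,\qquad\lambda=\tfrac34(1-\ve),
\]
equation \eqref{eq-GJMS} becomes
\begin{equation}\label{eq-MAIN}
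-\Delta u+\lambda u=u^5\quad\text{on }\S^3 .
\end{equation}

Brezis and Li \cite{BL} studied this equation on general closed three-manifolds and showed that positive solutions are constant for small $\lambda>0$. Brezis and Peletier \cite{BP} studied axially symmetric solutions on $\S^3$ and found non-constant ones for large $\lambda$. For a related system on $\S^3$, Hebey and Wei \cite{HW} constructed solutions with several peaks near a discrete set of resonant parameters. Blow-up analysis in dimension three \cite{LZ,Druet} applies near $\lambda=3/4$, but does not give an explicit range of uniqueness. We know of no explicit $\lambda>3/4$ for which the positive solutions of \eqref{eq-MAIN} had been classified.

In the borderline case $n=2s$ the nonlinearity is exponential, and rigidity beyond the conformal value is the subject of the Chang--Yang conjecture. It was proved on $\S^2$ by Gui and Moradifam \cite{GM}; for higher dimensions see \cite{GLWY,GHLWXY}. There the total mass is prescribed by the equation. For \eqref{eq-MAIN} the energy $\int u^6$ is not prescribed, and we take a different route. Its first step is a pointwise estimate. We write $T^\circ$ for the trace-free part of a symmetric tensor $T$.

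\begin{theorem}\label{thm-Hessian}
Let $3/4<\lambda\le1$ and let $u$ be a positive solution of \eqref{eq-MAIN}. Put
\[
w=u^{-2},\qquad w_0=\max_{\S^3}w,\qquad\delta=\min\Big\{\frac25,\frac8{5w_0}\Big\},
\]
and let $\Lambda$ be the largest eigenvalue of $E=-w^{-1}(\nabla^2w)^\circ$. Then $w_0\ge1$ and
\begin{equation}\label{eq-Hessian}
\frac{|\nabla w|^2}{2w}+\frac2{3w}+w\max\Big\{\Lambda+\frac{2\lambda}3,\ 2-\delta\Big\}\le(2-\delta)w_0+\frac2{3w_0}\quad\text{on }\S^3 .
\end{equation}
\end{theorem}

From this estimate we derive our main result.

\begin{theorem}\label{thm-Liouville}
Let $3/4<\lambda\le1$, that is, $-1/3\le\ve<0$. Then every positive solution of \eqref{eq-MAIN} is the constant $\lambda^{1/4}$.
\end{theorem}

The conclusion fails for every larger value of $\lambda$.

\begin{theorem}\label{thm-Existence}
For every $\lambda>1$, equation \eqref{eq-MAIN} has a non-constant positive solution with $u(-x)=u(x)$.
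\end{theorem}

For $\lambda=3/4$, each non-constant positive solution has a single maximum point \cite{Obata}, so it does not descend to a non-trivial smooth quotient of $\S^3$. Together with the known case $\lambda<3/4$, the two theorems therefore give a complete answer.

\begin{corollary}\label{cor-Complete}
Equation \eqref{eq-MAIN} has a non-constant positive solution if and only if $\lambda=3/4$ or $\lambda>1$. On a spherical space form $\S^3/\Gamma\ne\S^3$, the same equation has no such solution for $\lambda\le1$. On $\mathbb{RP}^3$ it has one if and only if $\lambda>1$.
\end{corollary}

Two comments are in order.

\begin{itemize}
\item The threshold $\lambda=1$ is invisible to linearization, since the constant solution is non-degenerate for all $3/4<\lambda<2$. It comes from blow-up at two antipodal points. Away from these points the limiting profile is $1/\sin\theta$, where $\theta$ is the distance to either of them, and this function solves $-\Delta u+u=0$. Its tensor $E$ has the constant eigenvalues $4/3$, $-2/3$, $-2/3$. The auxiliary function in Section \ref{sec-Hessian} is modelled on this profile.

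\item Our argument uses both $n=3$ and $s=1$. We do not determine the range of rigidity of \eqref{eq-GJMS} for other orders.
\end{itemize}

The proof of Theorem \ref{thm-Liouville} has two cases. If $w_0\le4$, the bound on $\Lambda$ in \eqref{eq-Hessian} controls the cubic term in an integral identity which involves one more derivative than Obata's. This gives $E=0$. If $w_0>4$, the gradient bound in \eqref{eq-Hessian} keeps the peaks of $u$ away from the hemisphere centered at a minimum point of $u$. The linearized operator then satisfies the maximum principle on that hemisphere, and we can compare $u$ with its reflection. The Kazdan--Warner identity \cite{KW} turns the comparison into an equality.

Several tools are borrowed. The tensor $E$ is Obata's, and the function $P$ below is the usual $P$-function associated with it; see for instance \cite{Wang}. Rotating a test tensor to gain a good term in the maximum principle is a device from the study of curvature flows; see \cite{Andrews}. The proof of Theorem \ref{thm-Existence} uses standard shooting and variational methods, and we claim no novelty for it when $\lambda>2$.

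Section \ref{sec-Identities} collects the differential identities. The three theorems are proved in Sections \ref{sec-Hessian}, \ref{sec-Liouville} and \ref{sec-Existence}. An elementary algebraic lemma is verified in Appendix \ref{apd-algebra}.

\section{From the equation to a trace-free tensor}\label{sec-Identities}

In this section $\lambda$ is arbitrary and $u$ is a positive solution of \eqref{eq-MAIN} on an open subset of $(\S^3,g)$. With $w$ and $E$ as in Theorem \ref{thm-Hessian}, we set
\begin{gather*}
k=-\ve=\tfrac43\lambda-1,\qquad p=-\frac{\nabla w}w,\qquad q=Ep,\qquad m=q+kp,\\
W=2u^4=\frac2{w^2},\qquad S=\tfrac32(1+k)-W,\qquad\sigma=\tfrac13S-\tfrac12|p|^2 .
\end{gather*}
Equation \eqref{eq-MAIN} says that $\dv p=S-|p|^2/2$. Hence
\begin{equation}\label{eq-Dp}
\nabla p=E+p\otimes p+\sigma g .
\end{equation}
We also define
\[
P=w(1+k-\sigma)=\frac{|\nabla w|^2}{2w}+\frac2{3w}+\frac{1+k}2\,w,\qquad\cL=\Delta+\nabla_p .
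\]
On functions, $\cL=w\dv(w^{-1}\nabla\,\cdot\,)$.

\begin{lemma}\label{lem-Identities}
The tensor
\begin{equation}\label{eq-B}
B_{lij}=\nabla_lE_{ij}-p_lE_{ij}-m_lg_{ij}
\end{equation}
is totally symmetric, with trace $-3m$. Moreover,
\begin{gather}
\dv E=q-2m,\qquad\dv q=|E|^2-2k|p|^2,\label{eq-div}\\
\nabla P=wq,\qquad\cL P=w\big(|E|^2-2k|p|^2\big),\qquad\cL w=w\big(\tfrac12|p|^2-S\big),\label{eq-LP}\\
\cL E=3\big(1-k+|p|^2\big)E-3\big(E^2+p\otimes q+q\otimes p+k\,p\otimes p\big)^\circ .\label{eq-LE}
\end{gather}
Finally, for $e\in\S^3$ and $x_e=x\cdot e$,
\begin{equation}\label{eq-KW}
\dv\big(u^2E\nabla x_e\big)=-2k\,\nabla(u^2)\cdot\nabla x_e .
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{eq-Dp}, $\nabla W=2Wp$ and $2\sigma+|p|^2+\frac23W=1+k$ we get
\[
\nabla\sigma=(\sigma-1)p-m .
\]
This gives $\nabla P=wq$. Next we insert \eqref{eq-Dp} into the Ricci identity $\nabla_l\nabla_ip_j-\nabla_i\nabla_lp_j=g_{lj}p_i-g_{ij}p_l$ and obtain
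\begin{equation}\label{eq-Codazzi}
\nabla_lE_{ij}-\nabla_iE_{lj}=p_lE_{ij}-p_iE_{lj}+m_lg_{ij}-m_ig_{lj}.
\end{equation}
Thus $B$ is totally symmetric, and comparing its traces gives $\dv E=q-2m$. The remaining formulas in \eqref{eq-div} and \eqref{eq-LP} follow from \eqref{eq-Dp}. Identity \eqref{eq-KW} holds because $\nabla(u^2)=u^2p$ and $\nabla^2x_e=-x_eg$.

To prove \eqref{eq-LE}, write $\equiv$ for equality of symmetric trace-free parts. We apply $\nabla_l$ to \eqref{eq-Codazzi} and use the commutation formula
\begin{equation}\label{eq-commute}
\nabla_l\nabla_iE_{lj}=\nabla_i(\dv E)_j+3E_{ij}.
\end{equation}
The result is
\[
\Delta E\equiv-2\nabla q+\nabla_pE+\big(3-3k+2\sigma+|p|^2\big)E-E^2-k\,p\otimes p .
\]
Contracting \eqref{eq-Codazzi} with $p_l$ and using \eqref{eq-Dp} gives
\[
\nabla q\equiv\nabla_pE+\big(\sigma-|p|^2\big)E+E^2+3\,p\otimes q+k\,p\otimes p .
\]
The last two relations yield \eqref{eq-LE}.
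\end{proof}

For a solution on the whole sphere, integrating \eqref{eq-div} and \eqref{eq-KW} gives the identities of Obata and of Kazdan and Warner:
\begin{equation}\label{eq-OKW}
\int_{\S^3}|E|^2=2k\int_{\S^3}|p|^2,\qquad k\int_{\S^3}u^2x_e=0 .
\end{equation}
For $k<0$ the first identity shows that $u$ is constant. In the next two sections we assume $0<k\le1/3$.

\section{A maximum principle for the Hessian: proof of Theorem \ref{thm-Hessian}}\label{sec-Hessian}

The natural auxiliary function is $P+w\Lambda$. It satisfies a maximum principle where the two largest eigenvalues of $E$ differ by at least $6k$. Elsewhere we add a small convex correction.

Let $\Lambda=\Lambda_1\ge\Lambda_2\ge\Lambda_3$ be the eigenvalues of $E$, and put
\begin{equation}\label{eq-f}
\begin{gathered}
d=\Lambda_1-\Lambda_2,\qquad\tau=\frac{\Lambda_2-\Lambda_3}2,\qquad t=(6k-d)_+,\\
a=\frac t{27k}\in\Big[0,\frac29\Big],\qquad f=\Lambda+\frac{t^2}{54k},\\
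(a_1,a_2,a_3)=(1-a,a,0),\qquad b_i=3a_i-1,\qquad J=\sum_ia_i\Lambda_i .
\end{gathered}
\end{equation}
In this section repeated indices are not summed. We define
\[
Z=2|E|^2-3\sum_ia_i\Lambda_i^2-6k(f-J)
\]
and, for real parameters $h_1,h_2,h_3,\rho_2,\rho_3$,
\begin{equation}\label{eq-C}
\begin{split}
C_i={}&\frac{J+f}2-2k+b_i\Big(k-\frac{\Lambda_i}2\Big)+h_i\big[4f-6J-4\Lambda_i+b_i(2\Lambda_i+4k)\big]\\
&-2h_i^2(J+b_i\Lambda_i)+4aR_i ,
\end{split}
\end{equation}
where $R_1=0$ and
\begin{align*}
R_2&=\rho_2(2f-2\Lambda_2-\Lambda_1+k)-\tau\rho_2(1+2h_2+\rho_2)-t(1-2a)^2\rho_2^2,\\
R_3&=\rho_3(f-\Lambda_3+\Lambda_1-k)-\tau\rho_3(1+2h_3+\rho_3)-t(1-a)^2\rho_3^2 .
\end{align*}

\begin{lemma}\label{lem-Max}
Suppose that $P+wf$ has a local maximum at $x_*$. Let $p_i$ be the components of $p(x_*)$ in an orthonormal basis in which $E(x_*)=\diag(\Lambda_1,\Lambda_2,\Lambda_3)$. Then, for every choice of the parameters,
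\begin{equation}\label{eq-Max}
Z+\tfrac32(1-3k)(2J-f)+Wf+\sum_iC_ip_i^2\le0\quad\text{at }x_* .
\end{equation}
\end{lemma}

\begin{proof}
Since $f$ need not be smooth, we touch it from below by a smooth function. Let $y$ be the normal coordinates defined by the given basis, and extend the basis by parallel transport along geodesics from $x_*$. For $i\ne j$ let $\omega_{ij}=\frac12+h_i$, with the two exceptions
\[
\omega_{23}=\tfrac12+h_2+\rho_2,\qquad\omega_{32}=\tfrac12+h_3+\rho_3 .
\]
Let $\nu_1=0$, $\nu_2=2(1-2a)\rho_2$ and $\nu_3=2(1-a)\rho_3$. With $a$ and $p_i$ frozen at $x_*$, define a skew-symmetric matrix $\Omega$ and a function $\alpha$ by
\[
\Omega_{ij}(y)=\omega_{ij}p_iy_j-\omega_{ji}p_jy_i,\qquad\alpha(y)=a\Big(1-\sum_i\nu_ip_iy_i\Big).
\]
Then set
\[
A=e^{\Omega}\diag(1-\alpha,\alpha,0)e^{-\Omega},\qquad F=\langle A,E\rangle+6k\alpha-\tfrac{27}2k\alpha^2 .
\]
Near $x_*$ we have $0\le\alpha\le1/2$, so that $\langle A,E\rangle\le\Lambda-\alpha d$. It follows that $F\le f$ near $x_*$, with equality at $x_*$. Hence $P+wF$ has a local maximum at $x_*$. From now on we compute at this point.

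The first derivatives of $\Omega$ do not contribute to $\nabla F$, because $A$ and $E$ are diagonal. Those of $\alpha$ do not contribute either, because $\alpha\equiv0$ or $6k-d=27ka$. So $\nabla(P+wF)=0$ and \eqref{eq-LP} give
\begin{equation}\label{eq-gradF}
\sum_ja_j\nabla_iE_{jj}=\nabla_iF=(f-\Lambda_i)p_i .
\end{equation}
Next we have
\[
\cL F=\langle A,\cL E\rangle+2\langle\nabla A,\nabla E\rangle+\langle\Delta A,E\rangle-27k|\nabla\alpha|^2 .
\]
The last three terms add up to $\Gamma_1+\Gamma_2+\Gamma_3$, where
\begin{align*}
\Gamma_i={}&\sum_{j\ne i}(a_j-a_i)\big[4\omega_{ij}p_i\nabla_jE_{ij}-2\omega_{ij}^2(\Lambda_j-\Lambda_i)p_i^2\big]\\
&+2a\nu_ip_i\nabla_i(E_{11}-E_{22})-at\nu_i^2p_i^2 .
\end{align*}
By \eqref{eq-LP}, \eqref{eq-LE} and \eqref{eq-gradF},
\begin{equation}\label{eq-LPsi}
\begin{split}
0&\ge w^{-1}\cL(P+wF)\\
&=|E|^2-2k|p|^2+\cL F-2p\cdot\nabla F+f\big(\tfrac12|p|^2-S\big)\\
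&=Z+\tfrac32(1-3k)(2J-f)+Wf\\
&\quad+\sum_i\big[3J-\tfrac32f+2\Lambda_i-2k-b_i(2\Lambda_i+k)\big]p_i^2+\sum_i\Gamma_i .
\end{split}
\end{equation}

It remains to remove the derivatives of $E$ from $\Gamma_i$. For $j\ne i$, formula \eqref{eq-Codazzi} gives
\[
\nabla_jE_{ij}=\nabla_iE_{jj}-(\Lambda_i+\Lambda_j+k)p_i .
\]
Since $E$ is trace-free, $\sum_j(a_j-a_i)\nabla_iE_{jj}=\nabla_iF$. The derivative terms which contain $\rho_2$ or $\rho_3$ are
\begin{align*}
4a\rho_2p_2\big[-\nabla_2E_{33}+(1-2a)\nabla_2(E_{11}-E_{22})\big]&=8a\rho_2p_2\nabla_2F,\\
4a\rho_3p_3\big[\nabla_3E_{22}+(1-a)\nabla_3(E_{11}-E_{22})\big]&=4a\rho_3p_3\nabla_3F .
\end{align*}
Using \eqref{eq-gradF} again, we find
\[
\Gamma_i=\Big[(2+4h_i)\big(f-J-\Lambda_i+b_i(\Lambda_i+k)\big)-2\big(\tfrac12+h_i\big)^2(J+b_i\Lambda_i)+4aR_i\Big]p_i^2 .
\]
Inserting this into \eqref{eq-LPsi} gives \eqref{eq-Max}.
\end{proof}

The next lemma concerns three real numbers with sum zero. Its proof is given in Appendix \ref{apd-algebra}.

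\begin{lemma}\label{lem-Algebra}
Let $k>0$ and $f\ge14k/5$. Then
\[
2J\ge f,\qquad Z\ge-\frac{(4k-f)_+^2}{4k}\,f,
\]
and the parameters in \eqref{eq-C} can be chosen so that $C_1,C_2,C_3\ge0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-Hessian}]
Let $c=(3-k)/2-\delta$. Then
\[
c\ge\tfrac43-\delta\ge\tfrac{14}{15}\ge\tfrac{14}5k .
\]
Let $x_*$ be a maximum point of the continuous function
\[
\Psi=P+w\max\{f,c\}.
\]

Suppose that $f(x_*)\ge c$. Then $x_*$ is also a maximum point of $P+wf$, and both lemmas apply. The quantity $(4k-f)_+^2/(4k)$ is non-decreasing in $k$ for fixed $f>0$. Since $k\le1/3$ and $\delta w\le8/5$, we get
\[
\frac{(4k-f)_+^2}{4k}\le\frac34\Big(\frac43-f\Big)_+^2\le\frac34\delta^2<\frac{25}{32}\delta^2\le W\quad\text{at }x_* .
\]
By Lemma \ref{lem-Algebra}, the left hand side of \eqref{eq-Max} is then positive for suitable parameters. This is a contradiction.

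Thus $\Lambda\le f<c$ at $x_*$, and $\Psi=P+cw$ nearby. The condition $\nabla\Psi=0$ reads $Ep=cp$, which forces $p(x_*)=0$. The condition $\cL\Psi\le0$ now reads $|E|^2\le cS$. Hence $W(x_*)\le\frac32(1+k)\le2$, and so $1\le w(x_*)\le w_0$. Therefore
\[
\Psi\le\Psi(x_*)=(2-\delta)w(x_*)+\frac2{3w(x_*)}\le(2-\delta)w_0+\frac2{3w_0}.
\]
Since $f\ge\Lambda$ and $(1+k)/2=2\lambda/3$, this implies \eqref{eq-Hessian}.
\end{proof}

\section{Classification of solutions: proof of Theorem \ref{thm-Liouville}}\label{sec-Liouville}

Let $u$ be as in Theorem \ref{thm-Liouville}, and let $M$ denote the right hand side of \eqref{eq-Hessian}. The theorem follows from the two lemmas of this section.

\begin{lemma}\label{lem-Small}
If $w_0\le4$, then $u$ is constant.
\end{lemma}

\begin{proof}
We decompose the tensor \eqref{eq-B} as
\[
B_{lij}=B^\circ_{lij}-\tfrac35(m_lg_{ij}+m_ig_{jl}+m_jg_{li}).
\]
With summation over repeated indices, put $\xi=B^\circ_{lij}p_lE_{ij}$. Let $r=kp$, so that $m=q+r$. Then
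\[
|B|^2=|B^\circ|^2+\tfrac{27}5|m|^2,\qquad B_{lij}p_lE_{ij}=\xi-\tfrac65q\cdot m .
\]
From \eqref{eq-Dp}, \eqref{eq-B} and \eqref{eq-div} we compute
\begin{align*}
\nabla_lE_{ij}\nabla_iE_{lj}-|\dv E|^2+3|E|^2&=|B^\circ|^2+2\xi-\tfrac{18}5\big(q\cdot r+|r|^2\big)+3|E|^2,\\
-k\dv q&=2|r|^2-k|E|^2,\\
\dv\big(|E|^2p\big)&=2\xi-\tfrac{12}5\big(|q|^2+q\cdot r\big)+\big(\tfrac32|p|^2+S\big)|E|^2,\\
\dv(Eq)&=\xi+\tfrac45|q|^2-\tfrac{11}5q\cdot r+\tr E^3+\sigma|E|^2 .
\end{align*}
Each line has integral zero; for the first one this follows from \eqref{eq-commute}. Adding them with the weights $1$, $\frac52$, $-\frac13$, $-\frac45$ gives
\begin{equation}\label{eq-Third}
\int_{\S^3}\Big[T+\big(3-\tfrac52k-\tfrac35S-\tfrac1{10}|p|^2\big)|E|^2-\tfrac45\tr E^3\Big]=0,
\end{equation}
where
\[
T=|B^\circ|^2+\tfrac8{15}\xi+\tfrac75|r|^2-\tfrac{26}{25}q\cdot r+\tfrac4{25}|q|^2 .
\]
We have $|\xi|\le|B^\circ||p||E|$, and $|q|^2\le\frac23|p|^2|E|^2$ because $E$ is trace-free. Completing squares gives
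\[
T\ge-\tfrac{16}{225}|p|^2|E|^2-\tfrac1{25}|q|^2\ge-\tfrac1{10}|p|^2|E|^2 .
\]
Also $\tr E^3=3\Lambda(\Lambda^2/4-\tau^2)\le\frac12\Lambda|E|^2$. Thus the integrand in \eqref{eq-Third} is at least $K|E|^2$, where
\[
K=3-\tfrac52k-\tfrac35S-\tfrac25\big(\Lambda+\tfrac12|p|^2\big).
\]

Since $1\le w_0\le4$, we have $\delta=\frac25$ and $M\le\frac{32}5+\frac16<\frac{20}3$. By Theorem \ref{thm-Hessian},
\[
\Lambda+\frac{|p|^2}2\le\frac Mw-\frac{1+k}2-\frac W3 .
\]
Consequently
\[
K\ge\frac{23}{10}-\frac{16}5k+\frac{11}{15}W-\frac{2M}{5w}\ge\frac{37}{30}-\frac8{3w}+\frac{22}{15w^2}>0,
\]
because $(8/3)^2<4\cdot\frac{37}{30}\cdot\frac{22}{15}$. Hence $E\equiv0$, and \eqref{eq-OKW} gives $p\equiv0$.
\end{proof}

\begin{lemma}\label{lem-Large}
The case $w_0>4$ does not occur.
\end{lemma}

\begin{proof}
Suppose that $w_0>4$, so that $\delta w_0=8/5$. Choose $x_0$ with $w(x_0)=w_0$, and let $\theta$ be the distance to $x_0$.

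\smallskip
\noindent\textbf{An upper bound for $u$.} Put $\beta=\sqrt{4-2\delta}\in[4/\sqrt5,2)$ and $w_1=4/(3\beta^2w_0)<w_0$. Estimate \eqref{eq-Hessian} implies
\[
|\nabla w|^2\le2Mw-\beta^2w^2-\tfrac43=\beta^2(w_0-w)(w-w_1).
\]
In particular $w_1\le w\le w_0$. The function
\[
\overline w(\theta)=w_0\cos^2(\beta\theta/2)+w_1\sin^2(\beta\theta/2)
\]
decreases from $w_0$ to $w_1$ on $[0,\pi/\beta]$, and it satisfies the gradient bound with equality. So the continuous function $\overline w^{-1}\circ w$, where $\overline w^{-1}$ is the inverse function, has gradient at most $1$ wherever $w_1<w<w_0$. It is therefore $1$-Lipschitz. As it vanishes at $x_0$, we obtain
\begin{equation}\label{eq-Upper}
u^4\le\frac1{\overline w(\theta)^2}\quad\text{for }\theta\le\pi/\beta .
\end{equation}

\smallskip
\noindent\textbf{A supersolution.} Define $\varrho>0$ and $\Theta\in[0,\pi/2]$ on $[0,\pi/\beta]$ by
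\[
\varrho e^{i\Theta}=\sqrt{w_0}\cos(\beta\theta/2)+i\sqrt{w_1}\sin(\beta\theta/2).
\]
Then $\varrho^2=\overline w$, $\varrho^2\Theta'=1/\sqrt3$ and $\varrho''=\varrho\,(\Theta')^2-\beta^2\varrho/4$. Hence $y=\varrho\sin4\Theta$ solves
\[
y''+\Big(\frac{\beta^2}4+\frac5{\overline w^2}\Big)y=0 .
\]
Using $\cot z\le1/z$ with $z=\pi(2-\beta)/4$, together with $(2-\beta)(2+\beta)=2\delta$, we get
\[
\tan\Theta(\pi/2)=\frac{2\tan(\beta\pi/4)}{\sqrt3\,\beta w_0}\le\frac{4(1+2/\beta)}{\sqrt3\,\pi\,\delta w_0}\le\frac{5(2+\sqrt5)}{4\sqrt3\,\pi}<1 .
\]
So there is $\eta>0$ with $\pi/2+\eta<\pi/\beta$ and $\Theta(\pi/2+\eta)<\pi/4$. The function $\chi=y/\sin\theta$ is smooth and positive on the ball $\{\theta\le\pi/2+\eta\}$, and $\Delta\chi=(y''+y)/\sin\theta$. By \eqref{eq-Upper}, on this ball
\begin{equation}\label{eq-Super}
(-\Delta+\lambda-5u^4)\chi\ge\big(\tfrac14\beta^2-1+\lambda\big)\chi>0 .
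\end{equation}

\smallskip
\noindent\textbf{Reflection.} Let $e\in\S^3$ be at distance less than $\eta$ from $x_0$. The closed hemisphere $H=\{x_e\ge0\}$ lies in the ball above. Put
\[
u_e(x)=u(x-2x_ee),\qquad z=u-u_e .
\]
Then $z=0$ on $\partial H$, and $(-\Delta+\lambda-5u^4)z\le0$ wherever $z>0$. By \eqref{eq-Super}, the quotient $z/\chi$ cannot have a positive maximum in $H$. Thus $u\le u_e$ in $H$. On the other hand, \eqref{eq-OKW} gives
\[
\int_H(u^2-u_e^2)\,x_e=0 .
\]
It follows that $u=u_e$ for all $e$ near $x_0$.

Composing two such reflections, we see that $u$ is invariant under small rotations in any two-dimensional subspace containing $x_0$. It is then invariant under all such rotations, and these move $x_0$ to any point of $\S^3$. So $u$ is constant. But then $w_0=\lambda^{-1/2}<4$, a contradiction.
\end{proof}

\section{Optimality of the range: proof of Theorem \ref{thm-Existence}}\label{sec-Existence}

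\subsection{The case $1<\lambda<2$}
For $b>0$ let $u_b$ solve
\[
u''+2\cot\theta\,u'=\lambda u-u^5,\qquad u(0)=b,\quad u'(0)=0 .
\]
It exists on $[0,\pi/2]$, because $(u')^2-\lambda u^2+u^6/3$ is non-increasing there. Let $\mathcal B$ be the open set of those $b>\lambda^{1/4}$ for which $u_b>0$ on $[0,\pi/2]$ and $u_b'(\pi/2)>0$.

At $b=\lambda^{1/4}$ we have $\partial_bu_b=\sin(\kappa\theta)/(\kappa\sin\theta)$, where $\kappa=\sqrt{1+4\lambda}\in(2,3)$. The derivative of this function at $\pi/2$ is $\cos(\kappa\pi/2)<0$. Hence $\mathcal B$ contains no $b$ close to $\lambda^{1/4}$.

We claim that $\mathcal B$ contains all large $b$. Put
\[
\gamma=\tfrac23(b^2-\lambda b^{-2}),\qquad\widetilde w=\gamma^{-1}u_b^{-2},\qquad h=\widetilde w'/\sin\theta .
\]
Then $h(0)=1$, and $\widetilde w(0)\to0$ as $b\to\infty$. With $x_e=\cos\theta$, identity \eqref{eq-KW} becomes
\[
\big(\widetilde w^{-2}\sin^4\theta\;h'\big)'=-3k\,\widetilde w^{-2}\sin^4\theta\;h .
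\]
As long as $\frac12\le h\le1$ and $\theta\le\pi/2$, the function $\widetilde w$ is comparable to $\widetilde w(0)+\theta^2$. The weight $\widetilde w^{-2}\sin^4\theta$ is then comparable to an increasing function. Integrating, we get $-C\theta\le h'\le0$ with $C$ independent of $b$. These bounds therefore persist on an interval $[0,\theta_1]$ independent of $b$. On this interval $u_b>0$ and, uniformly in $b$,
\[
\widetilde w=\widetilde w(0)+\tfrac12\theta^2+O(\theta^4).
\]
The functions $y_b=\sqrt\gamma\,u_b\sin\theta$ solve
\[
y''=(\lambda-1)y-\frac{y^5}{\gamma^2\sin^4\theta},
\]
and their Cauchy data at $\theta_1$ are bounded. As $b\to\infty$, they subconverge in $C^1_{\rm loc}((0,\pi/2])$ to a solution of $y''=(\lambda-1)y$ with $y=\sqrt2+O(\theta^2)$. The limit must be $\sqrt2\cosh(\sqrt{\lambda-1}\,\theta)$, which is positive and has positive derivative at $\pi/2$. This proves the claim.

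Now let $b=\inf\mathcal B>\lambda^{1/4}$. Then $u_b\ge0$ on $[0,\pi/2]$ and $u_b'(\pi/2)\ge0$. Any zero of $u_b$ would be a double zero, so $u_b>0$. As $b\notin\mathcal B$, we have $u_b'(\pi/2)=0$. Reflection across the equator gives the required solution.

\subsection{The case $\lambda\ge2$}
Here we integrate with respect to the normalized measure of $\S^3\subset\mathbb C^2$, and we set
\[
\cQ(u)=\Big(\int u_+^6\Big)^{-1/3}\int\big(|\nabla u|^2+\lambda u^2\big).
\]
Suppose, for a contradiction, that every even positive solution is constant.

Functions invariant under the Hopf action $x\mapsto e^{i\vartheta}x$ are even and descend to $\S^2$, where the exponent is subcritical. So $\cQ$ attains its minimum among them. By our assumption, the only minimizers are the positive constants. For $\int\zeta=0$ we have
\begin{equation}\label{eq-Second}
\cQ(1+\zeta)=\lambda+\int\big(|\nabla\zeta|^2-4\lambda\zeta^2\big)+o\big(\|\zeta\|_{H^1}^2\big).
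\end{equation}
The Hopf invariant spherical harmonics of degree two form a three-dimensional space $N$, and their eigenvalue is $8$. This is a contradiction if $\lambda>2$.

Let $\lambda=2$. We work in the space $X\subset H^1(\S^3)$ of functions with $u(ix)=u(x)$. They are even, and they descend to the lens space $\S^3/\mathbb Z_4$.

\smallskip
\noindent\textbf{The constant is a strict local minimum.} The only spherical harmonics of degree one, two or three in $X$ are those in $N$. Write $u=1+\eta+\zeta$, with $\eta\in N$ and $\zeta\in X$ orthogonal to $N$ and to the constants. By \eqref{eq-Second}, the $C^2$ functional $\cQ$ is uniformly convex in $\zeta$ near $(\eta,\zeta)=0$. For small $\eta$ it has a unique small minimizer $\zeta(\eta)$, which depends continuously on $\eta$. By uniqueness, $\zeta(\eta)$ is Hopf invariant. Therefore
\[
\cQ(1+\eta+\zeta)\ge\cQ\big(1+\eta+\zeta(\eta)\big)+C^{-1}\|\zeta-\zeta(\eta)\|_{H^1}^2,
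\]
and the first term on the right exceeds $2$ unless $\eta=0$. Since $N$ has finite dimension, the infimum of $\cQ$ over the boundary of a small neighborhood of $1$ in $\{u\in X:\int u_+^6=1\}$ exceeds $2$.

\smallskip
\noindent\textbf{A path below the level $3$.} Let $e_1,\dots,e_4$ be a $\mathbb Z_4$-orbit. For $0\le\ell<1$ put
\[
V_j=\frac{\sqrt{1-\ell^2}}{1-\ell\,x\cdot e_j},\qquad U_\ell=\Big(\sum_{j=1}^4V_j\Big)^{1/2}\in X,\qquad\mu=\frac{2\sqrt{1-\ell^2}}{1+\sqrt{1-\ell^2}} .
\]
Each $V_j^{1/2}$ solves $-\Delta v+\frac34v=\frac34v^5$. Direct computation gives
\[
\int V_j^3=1,\qquad\int V_j^2=\int V_j=\mu,\qquad V_j\ge\frac\mu4 .
\]
Since $|\nabla U_\ell|^2\le\sum_j|\nabla V_j^{1/2}|^2$, we have $\int(|\nabla U_\ell|^2+2U_\ell^2)\le3+5\mu$. Jensen's inequality gives $\int U_\ell^6\ge(4\mu)^3$. Expanding the cube gives $\int U_\ell^6\ge4+9\mu^2$. Hence
\[
\cQ(U_\ell)\le\frac{3+5\mu}{\max\{4\mu,(4+9\mu^2)^{1/3}\}}<3,
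\]
where the first entry of the maximum is used for $\mu>3/7$ and the second for $\mu\le3/7$. Moreover, $U_0$ is constant and $\limsup_{\ell\to1}\cQ(U_\ell)\le3\cdot4^{-1/3}<2$.

\smallskip
\noindent\textbf{Conclusion.} The mountain pass theorem gives a Palais--Smale sequence for $\cQ$ on $\{u\in X:\int u_+^6=1\}$ at a level $c\in(2,3)$. Its negative parts tend to zero in $H^1$. Multiplying its positive parts by $c^{1/4}$, we get a non-negative Palais--Smale sequence for \eqref{eq-MAIN} on $\S^3/\mathbb Z_4$.

We apply Struwe's theorem \cite{Struwe}, in its form for closed manifolds \cite[Chapter 3]{DHR}. It says that a subsequence splits into a non-negative solution $u_\infty$, finitely many standard bubbles and a remainder tending to zero in $H^1$, and that the energies add up. A bubble on the quotient lifts to four bubbles on $\S^3$, each contributing $(3/4)^{3/2}$. Thus
\[
c^{3/2}=\int u_\infty^6+\frac j2\,3^{3/2}\quad\text{for some integer }j\ge0 .
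\]
By our assumption, $\int u_\infty^6$ equals $0$ or $2^{3/2}$. Since $\frac123^{3/2}<2^{3/2}$, the right hand side cannot lie in the interval $(2^{3/2},3^{3/2})$. This contradiction proves Theorem \ref{thm-Existence}. \qed

\appendix

\section{The algebraic inequalities: proof of Lemma \ref{lem-Algebra}}\label{apd-algebra}

By homogeneity in $(E,k)$ we may take $k=1$, so that $f\ge14/5$. We have
\[
\Lambda_2=-\tfrac12\Lambda+\tau,\quad\Lambda_3=-\tfrac12\Lambda-\tau,\quad d=\tfrac32\Lambda-\tau,\quad|E|^2=\tfrac32\Lambda^2+2\tau^2,\quad J=\Lambda-ad .
\]
If $d\ge6$, then $a=0$, $f=J=\Lambda$ and $Z=4\tau^2$. With all parameters equal to zero we get $C_1=0$, $C_3=(d-6)/2$ and $C_2=C_3+\tau$. So the lemma holds in this case.

From now on let $d<6$. We write
\[
x=\Lambda-4,\qquad\phi=f-\Lambda=\frac{at}2=\frac{t^2}{54},
\]
and we shall often use
\begin{equation}\label{eq-A0}
t=6-d=6-\tfrac32\Lambda+\tau\in(0,6],\qquad a=\frac t{27}\le\frac29,\qquad ad=6a-2\phi .
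\end{equation}
First, $f-J=t(12-t)/54\le2/3$, which gives $2J\ge f$.

\smallskip
\noindent\textbf{Estimate of $Z$.} Let $\psi(t)=t^2(9-t)/27$. On $[0,6]$ we have $\psi'\ge0$ and $\psi''\ge-2/3$. A direct computation gives
\[
Z=4\tau^2+3ad(\Lambda_1+\Lambda_2-2)-6\phi=4\tau^2+\tfrac43\tau\psi'(t)-\psi(t).
\]
Since $(4-f)_+\le6/5$, there is $t_0\in[0,2]$ with
\[
\tfrac23t_0-\tfrac1{54}t_0^2=(4-f)_+ .
\]
We claim that $Z\ge-\psi(t_0)$. This is clear if $t\le t_0$. If $t>t_0$, the identity $4-f=\frac23(t-\tau)-\frac1{54}t^2$ gives
\[
(t-t_0)\Big(1-\frac{t+t_0}{36}\Big)\le\tau,
\]
and so $t-t_0\le\frac43\tau$. By Taylor's formula, $\psi(t_0)\ge\psi(t)-\frac43\tau\psi'(t)-\tau^2$, which proves the claim.

If $f\ge4$, then $t_0=0$ and $Z\ge0$. If $f<4$, then $t_0\le\frac{27}{17}(4-f)$ and $9-t_0\le\frac{21}8(4-\frac23t_0)\le\frac{21}8f$. Hence
\[
\psi(t_0)\le\tfrac{567}{2312}(4-f)^2f\le\tfrac14(4-f)^2f .
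\]

\smallskip
\noindent\textbf{The coefficients $C_i$.} For $i=1,2,3$, the numbers $J+b_i\Lambda_i$ are at most $3\Lambda$, $d+2a\tau$ and $d+2\tau$, respectively. Thus \eqref{eq-C} gives
\begin{align*}
C_1&\ge\tfrac32(\phi+ax)-2h_1(x+4\phi+3ax)-6h_1^2\Lambda,\\
C_2&\ge-\tfrac12t+\tau+\tfrac12\phi+3a-a\tau+h_2\big[x-6\tau+4\phi+a(4d+4\tau+12)\big]\\
&\quad-2h_2^2(d+2a\tau)+4aR_2,\\
C_3&\ge-\tfrac12t+\tfrac32\phi-3a+h_3\big[x+6\tau+4\phi+6ad\big]-2h_3^2(d+2\tau)+4aR_3 .
\end{align*}

\smallskip
\noindent\textbf{Estimate of $C_1$.} If $\phi+ax\ge0$, we take $h_1=0$. Otherwise $x<0$, so that $\Lambda<4$ and $t\ge\frac32|x|$. In this case we also have
\[
-(x+4\phi+3ax)\ge(1-a)|x|\ge\tfrac79|x| .
\]
With $h_1=a/2$ we get
\[
\frac{C_1}a\ge\frac34t-\frac32|x|+\frac79|x|-\frac29t=\frac{19}{36}t-\frac{13}{18}|x|\ge0 .
\]

\smallskip
\noindent\textbf{Estimate of $C_2$.} We take $h_2=-a$ and $\rho_2=1/2$. Then
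\[
4R_2=4d+4\phi-2\Lambda+2-(3-4a)\tau-t(1-2a)^2,
\]
and $t(1-2a)^2=t-8(1-a)\phi\le t-6\phi$. By \eqref{eq-A0},
\[
\frac{C_2}a\ge\frac{39}2-3\Lambda-\frac{235}{36}t+\Big(\fr1a+2-4a^2\Big)\tau+18\phi .
\]
The coefficient of $\tau$ is at least $6$, and $12\phi=\frac29t^2\ge\frac89(t-1)$. Substituting $t=6-\frac32\Lambda+\tau$, we obtain
\[
\frac{C_2}a\ge\frac{131}{24}\Lambda+6\phi-\frac{137}9+\frac{13}{36}\tau\ge\frac{131}{24}f-\frac{137}9>0 .
\]

\smallskip
\noindent\textbf{Estimate of $C_3$.} We take $h_3=2a$ and $\rho_3=11/12$. Then
\[
4R_3=\tfrac{11}3\big(\tfrac52\Lambda+\phi-1\big)-\tfrac{44}3a\tau-\tfrac{121}{36}\big(\tau+t(1-a)^2\big),
\]
and $t(1-a)^2=t-2(2-a)\phi\le t-3\phi$. By \eqref{eq-A0},
\[
\frac{C_3}a\ge-\frac{169}6+\frac{67}6\Lambda-\frac{31}{18}t+\Big(12-\frac{92}3a-\frac{121}{36}\Big)\tau+\frac{55}4\phi .
\]
Substituting $t=6-\frac32\Lambda+\tau$ and using $a\le2/9$, we arrive at
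\[
\frac{C_3}a\ge\frac{55}4\Big(f-\frac{14}5\Big)+\frac{11}{108}\tau\ge0 .
\]
This proves Lemma \ref{lem-Algebra}. \qed

\end{document}
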